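\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\proof}{{\noindent \bf Proof. }}
\newcommand{\eproof}{\hfill$\Box$\medskip}
\newcommand{\tO}{\widetilde O}
\newcommand{\polylog}{\operatorname{polylog}}
\def\sF{{\cal F}}
\def\sG{{\cal G}}
\def\sD{{\cal D}}
\def\sP{{\cal P}}
\def\sQ{{\cal Q}}

\begin{document}

\title{\bf Nearly Optimal Deterministic Communication in Symmetric Radio Networks with Unknown Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a radio network of unknown topology, the standard deterministic way to let every node hear all its neighbors is to run a strongly-selective family (a superimposed code). This takes about $\min\{n,\Delta^2\}$ time-slots, where $\Delta$ is the maximum degree. Randomized protocols need only about $\Delta$.

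\noindent
We close this gap for symmetric networks, up to factors polylogarithmic in $n$. We give a deterministic protocol that performs {\em local broadcast} in $\tO(\Delta)$ time-slots, with $O(\log n)$-bit messages and no collision detection. From it we derive deterministic protocols for broadcast and gossiping in $\tO(D+\Delta)$ time-slots, where $D$ is the diameter, and for the multi-broadcast of $r$ messages with bounded bandwidth in $\tO(D+\Delta+r)$ time-slots. The previous bounds in these parameters were $\tO(D\Delta)$, $\tO(D\Delta^{3/2})$ and $\tO((D+r)\Delta^2)$. These protocols use spontaneous transmissions, are constructible in polynomial time, and are optimal up to polylogarithmic factors.

\noindent
We also consider the original model of Bar-Yehuda, Goldreich and Itai, in which nodes know their neighbors and may not transmit spontaneously. There we broadcast in $\tO(D\sqrt n)$ time-slots, which shows that the known $\Omega(\sqrt n)$ lower bound is nearly tight for networks of polylogarithmic diameter.
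\end{abstract}

\section{Introduction}

\subsection{Radio networks}

A {\em radio network} is a graph $G=(V,E)$ whose nodes work in synchronous {\em time-slots}. In each time-slot a node either transmits or listens. A listening node receives a message if exactly one of its neighbors transmits. Otherwise it receives nothing, and it cannot tell a collision from silence.

Except in Section~\ref{sec:directed}, the network is {\em symmetric}, that is, undirected. We write $\Delta$ for its maximum degree, $D$ for its diameter, $N(v)$ for the set of neighbors of $v$, and $N[v]$ for $N(v)\cup\{v\}$. Nodes have distinct labels in $[n]=\{1,\ldots,n\}$, and we identify a node with its label. The network is {\em unknown}: a node knows $n$ and its own label, but none of the edges. Enlarging $n$ by a constant factor, we assume that $n=2^b$ is sufficiently large and that $n\ge 4|V|$. The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$. Except in Section~\ref{sec:bgi}, protocols are {\em spontaneous}: all nodes start together, and may transmit before they have received anything.

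We study the following operations.
\begin{itemize}
\item In {\em local broadcast}, every node has one message to deliver to all its neighbors.
\item In {\em broadcast}, the message of one source must reach all nodes of a connected network.
\item In {\em multi-broadcast}, $r$ messages, held by arbitrary nodes and carrying distinct identifiers in $[n]$, must reach all nodes. {\em Gossiping} is the case of one message per node.
\end{itemize}
As in \cite{CMS01}, there are two bandwidth models. In the {\em Bounded-Bandwidth} (BB) model a transmission has $O(\log n)$ bits and contains at most one of the messages to be delivered. In the {\em Unbounded-Bandwidth} (UB) model its size is arbitrary.

We describe the spontaneous protocols as if upper bounds on $D$, $r$ and $\Delta$ were known, with $\Delta\le n/4$. They then terminate after a number of time-slots fixed in advance. Without this knowledge, one runs the protocol for $x=1,2,4,\ldots$, using $x$ in place of $D$ and $r$ and $\min\{x,n/4\}$ in place of $\Delta$. Our bounds for symmetric networks are linear in the parameters, so they remain valid for the completion time.

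\subsection{Previous results}

\noindent{\bf Local broadcast.}
Local broadcast is what is needed to run one round of a message-passing algorithm on a radio network, and it was studied for this purpose by Alon {\em et al} \cite{ABLP92}. With randomization, or with full knowledge of the graph, $O(\Delta\log n)$ time-slots suffice. The best deterministic bound for unknown networks has been $O(\min\{n,\Delta^2\log n\})$, the size of a strongly-selective family. Such families cannot be much smaller \cite{CMS01}. Recently, Garncarek {\em et al} \cite{GJKKM25} proved a nearly quadratic lower bound for a wider class of protocols, which they call quasi-adaptive, and gave faster protocols that rely on advice about the topology. For unrestricted deterministic protocols, the gap between $\Delta$ and $\Delta^2$ remained.

\medskip
\noindent{\bf Broadcast.}
Randomized broadcast takes $\tO(D)$ time-slots \cite{BGI92}. Clementi, Monti and Silvestri \cite{CMS01} gave a deterministic $\tO(D\Delta)$ protocol, and proved it nearly optimal on directed networks when $D\Delta\le n$; see \cite{CD18} for later refinements. On symmetric networks, spontaneous broadcast takes $O(n)$ time-slots \cite{CGGPR02}, and $\Omega(n)$ are needed even for constant diameter \cite{KP05}. Applied to networks with $\Delta$ nodes, the latter result gives the lower bound $\Omega(\Delta)$.

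In the model of \cite{BGI92}, nodes know the labels of their neighbors and protocols are not spontaneous. Kowalski and Pelc \cite{KP04} found that the linear lower bound stated in \cite{BGI92} does not hold in this model, and gave a sublinear protocol for $D=o(\log\log n)$. Brito and Vaya \cite{BV11} proved the lower bounds $\Omega(\sqrt n)$ for radius two and $\Omega(\sqrt{nD})$ in general. They expected the former to be far from optimal.

\medskip
\noindent{\bf Multi-broadcast.}
The protocols of \cite{CMS01} take $\tO((D+r)\Delta^2)$ time-slots in the BB model and $\tO(D\Delta^2)$ in the UB model. That paper left the true dependence on $\Delta$ as an open problem. For gossiping, G\k{a}sieniec and Lingas \cite{GL02} obtained $\tO(D\Delta^{3/2})$, still the best bound in these parameters listed in \cite{WC26}. On symmetric networks, multi-broadcast in the BB model takes $\tO(n+r)$ time-slots deterministically \cite{CKPR11} and $\tO(D+r)$ with randomization \cite{BII93,GH13b}.

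\subsection{Our results}

\noindent{\bf Local broadcast.}
Our main result is a deterministic protocol that performs local broadcast in $\tO(\Delta)$ time-slots in the BB model (Theorem~\ref{thm:main}). When it ends, every node knows its neighbors, and each further local broadcast takes $O(\Delta\log^2 n)$ time-slots.

\medskip
\noindent{\bf Broadcast.}
We obtain deterministic broadcast in $\tO(D+\Delta)$ time-slots (Theorem~\ref{thm:bb}). On symmetric networks, then, giving up randomization costs an additive term $\Delta$, whereas on directed networks it costs a factor $\Delta$. In the model of \cite{BGI92} we obtain $\tO(D\sqrt n)$ (Theorem~\ref{thm:bgi}). This is nearly optimal for polylogarithmic $D$, and sublinear for $D$ up to $\sqrt n/\polylog n$.

\medskip
\noindent{\bf Multi-broadcast.}
We obtain $\tO(D+\Delta+r)$ in the BB model (Theorem~\ref{thm:bb}) and $\tO(D+\Delta)$ in the UB model (Theorem~\ref{thm:ub}). For symmetric networks, this settles the problem of \cite{CMS01} up to polylogarithmic factors. For strongly connected directed networks, we gossip in $\tO(D^2\Delta)$ time-slots (Theorem~\ref{thm:dir}), which improves on \cite{GL02} when $D\le\sqrt\Delta/\polylog n$.

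\medskip
The table compares our bounds for symmetric networks with the best published ones known to us.

\begin{center}\small
\begin{tabular}{|l||c|c|c|}
\hline
 & Previous upper bound & Lower bound & This paper\\
\hline\hline
Local broadcast & $\tO(\min\{n,\Delta^2\})$ & $\Omega(\Delta)$ & $\tO(\Delta)$\\
Broadcast & $\tO(\min\{n,D\Delta\})$ & $\Omega(D+\Delta)$ & $\tO(D+\Delta)$\\
Multi-broadcast, BB & $\tO(\min\{n+r,(D+r)\Delta^2\})$ & $\Omega(D+\Delta+r)$ & $\tO(D+\Delta+r)$\\
Gossiping, UB & $\tO(\min\{n,D\Delta^{3/2}\})$ & $\Omega(D+\Delta)$ & $\tO(D+\Delta)$\\
\hline
Broadcast, model of \cite{BGI92} & $O(n)$; $o(n)$ if $D=o(\log\log n)$ & $\Omega(\sqrt{nD})$ & $\tO(D\sqrt n)$\\
\hline
\end{tabular}
\end{center}

\noindent
The protocol of the last row uses one family of sets obtained by the probabilistic method. All the other protocols are explicit, and their local computations take time polynomial in $n$. The hidden powers of $\log n$ are large, and we have not tried to reduce them.

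\subsection{Organization of the paper}

Section~\ref{sec:overview} explains the method. Section~\ref{sec:comb} contains the combinatorial tools. Section~\ref{sec:local} proves the main result, and Section~\ref{sec:multi} applies it to broadcast and multi-broadcast. Section~\ref{sec:bgi} treats the model with known neighbors. Section~\ref{sec:concl} lists what remains open.

\section{The techniques: an overview}\label{sec:overview}

A family $\sF$ of subsets of $[n]$ {\em isolates} an element $z$ of a set $Z$ if $F\cap Z=\{z\}$ for some $F\in\sF$. A set $X$ of nodes {\em runs} $\sF$ by spending one time-slot on each $F\in\sF$, in which the nodes of $X\cap F$ transmit. A node $v\notin X$ then hears exactly the isolated elements of $N(v)\cap X$.

\begin{defi}
A family $\sF$ is an {\em $(n,k,\delta)$-selector} if, for every $Z\subseteq[n]$ with $|Z|\le k$, it isolates all but at most $\delta|Z|$ elements of $Z$.
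\end{defi}

\noindent
This is a variant of the selectors of \cite{DGV05}. For $\delta=0$ it is a strongly-selective family, whose size is nearly quadratic in $k$ when $k\le\sqrt n$. For $\delta=1/\polylog n$, size $\tO(k)$ suffices. The whole difficulty of local broadcast therefore lies in the last few neighbors of each node.

Suppose that $v$ has already heard a set $A$ of its neighbors. If we permute the labels at random before running the selector again, then a given label outside $A$ is likely never to transmit together with a node of $A$. Node $v$ can check this for every label, without knowing which labels belong to its neighbors. So $v$ can recognize a short list of permutations under which it will hear half of its missing neighbors. Its neighbors, heard or not, must agree on such a list. We let them agree within clusters of small radius, by the method of conditional expectations for a pairwise independent family, as in \cite{L93,CPS17}.

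The main obstacle is to build the clusters. The deterministic clustering algorithms of Rozho\v n and Ghaffari \cite{RG20} and of Rozho\v n, Haeupler and Grunau \cite{RHG23} count the nodes of each cluster along a tree. This requires a node to reach one specific neighbor, which is the very problem we want to solve. A selector provides much less: an approximation of the {\em sum} of the values held by the neighbors of a node.

We show that approximate sums suffice. We keep the idea of \cite{RG20,RHG23} of separating cluster centers one label bit at a time, and we describe growing clusters by shifted distances, as in \cite{MPX13}. The new ingredient is a fractional count. Each node spreads one unit of weight over all its shortest paths to the growing centers, and each center decides when to stop from the amount that reaches it. No message is addressed to a particular node, and none is acknowledged.

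Once the clusters exist, the same method yields a schedule of polylogarithmic length in which every node hears some neighbor. Such a schedule provides collision detection, and then one hop costs $\polylog n$ time-slots instead of $\Delta$. This is why $D$ and $\Delta$ add in our bounds.

\section{Combinatorial results}\label{sec:comb}

\subsection{Selectors}

We use two known constructions, both computable in time polynomial in $n$. The first is that of $(n,k,0)$-selectors of size $O(k^2\log^2n)$, due to Kautz and Singleton \cite{KS64}. The second is the following disperser.

\begin{thm}\label{thm:tuz}{\em\cite{TUZ07}}
For every $1\le K\le n$ one can construct a bipartite graph with left side $[n]$, left degree $d\le\polylog n$ and $M\ge Kd/\polylog n$ right vertices, in which any $K$ left vertices have together at least $M/2$ neighbors.
\end{thm}

\noindent
The next theorem, apart from its last assertion, follows Indyk \cite{I02} and Chlebus and Kowalski \cite{CK05}.

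\begin{thm}\label{thm:sel}
Let $k\le n/4$ and $1/\polylog n\le\delta<1$. One can construct in polynomial time an $(n,k,\delta)$-selector of size $\tO(k)$ in which every element shares a set with at most $n/(4k)$ other elements.
\end{thm}

\proof
For each power of two $\ell<2k$, take the graph of Theorem~\ref{thm:tuz} with $K=\lceil\delta\ell/2\rceil$. Then $M\le 2Kd=\tO(k)$, and $\tau=\lceil 2\ell d/M\rceil$ is at most $\polylog n$. Intersect the neighborhood of every right vertex with every set of the Kautz--Singleton $(n,\tau,0)$-selector. Over all $\ell$ this gives $\tO(k)$ sets, and each element lies in at most $w=\polylog n$ of them.

Let $\ell/2<|Z|\le\ell$. Call a right vertex crowded if it has more than $\tau$ neighbors in $Z$. Fewer than $M/2$ vertices are crowded. Hence at most $K-1<\delta|Z|$ elements of $Z$ have only crowded neighbors. Every other element of $Z$ is isolated, by one of the sets of an uncrowded neighbor.

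Finally, cut each set into as few pieces as possible of size at most $\lceil n/(4kw)\rceil$. Isolated elements stay isolated. The sizes of the sets add up to at most $nw$, so at most $4kw^2$ sets are added. Each element now shares a set with at most $w\cdot n/(4kw)$ others.
\eproof

\subsection{Seeds and tests}

Identify $[n]$ with the field of $2^b$ elements. A {\em seed} is a pair $s=(\alpha,\beta)$ of field elements, written with $2b$ bits. It defines the map $h_s(u)=\alpha u+\beta$. For a random seed, the values $h_s(u)$ are uniform and pairwise independent. If $\alpha\ne0$, then $h_s$ is a permutation.

\begin{defi}
A {\em test} is a set of at least $n^2/8$ seeds. A list of seeds {\em meets} a test if it contains one of its elements.
\end{defi}

Fix $k\le n/4$. Let $\sF$ be a family given by Theorem~\ref{thm:sel}. Let $\sP$ be a partition of $[n]$ into $q$ equal parts, where $q$ is the power of two with $2k\le q<4k$. Let $\sQ=\{Q_1,\ldots,Q_b\}$, where $Q_j$ is a fixed set of $n/2^j$ elements.

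\begin{lem}\label{lem:tests}
Let $A\subseteq[n]$ with $1\le|A|\le k$, and let $u\in[n]\setminus A$. The seeds $s$ that satisfy any one of the following conditions form a test.
\begin{description}
\item[i).] $h_s$ is a permutation, and no set of $\sF$ contains both $h_s(u)$ and an element of $h_s(A)$.
\item[ii).] The part of $\sP$ that contains $h_s(u)$ is disjoint from $h_s(A)$.
\item[iii).] For some $j$, exactly one $x\in A$ has $h_s(x)\in Q_j$, and $h_s(u)\notin Q_j$.
\end{description}
\end{lem}

\proof
{\bf i).} Given $\alpha\neq0$, for each $x\in A$ the pair $(h_s(u),h_s(x))$ is a uniform pair of distinct elements. They share a set with probability at most $n/(4k(n-1))\le1/(2k)$. So the condition has probability at least $(1-1/n)/2$.

\noindent{\bf ii).} The condition fails with probability at most $k/q\le1/2$.

\noindent{\bf iii).} Choose $j$ such that $p=2^{-j}$ satisfies $1/4<p|A|\le1/2$. By pairwise independence, a given $x\in A$ is the only element of $A\cup\{u\}$ mapped into $Q_j$ with probability at least $p(1-p|A|)\ge p/2$. These $|A|$ events are disjoint, so their union has probability at least $1/8$.
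\eproof

\noindent
By averaging, some seed belongs to an eighth of any given collection of tests. Hence a node that knows at most $n^2$ tests can greedily find $O(\log n)$ seeds that meet them all.

\subsection{Families that measure a set}

The following lemma is needed only in Section~\ref{sec:bgi}.

\begin{lem}\label{lem:measure}
For every integer $\ell\ge1$ there is a family of $m=O(\ell\log n)$ subsets of $[n]$ with the following property. The number of its sets that intersect a set $Z\subseteq[n]$ in exactly one element is at least $m/16$ if $\ell/2<|Z|\le\ell$, and less than $m/16$ if $|Z|\ge16\ell$.
\end{lem}

\proof
Put each element in each set independently with probability $1/(2\ell)$. If $\ell/2<|Z|\le\ell$, a set intersects $Z$ in exactly one element with probability at least $1/8$. If $|Z|=16\ell$, it intersects $Z$ in at most one element with probability at most $17e^{-8}<1/32$. By Hoeffding's inequality, in either case the number of such sets is on the wrong side of $m/16$ with probability $e^{-\Omega(m)}$. There are at most $(n+1)^{16\ell}$ sets $Z$ of these sizes, so some family with $m=O(\ell\log n)$ works for all of them. Enlarging $Z$ cannot increase the number of sets that intersect it in at most one element.
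\eproof

\section{Local broadcast}\label{sec:local}

Throughout this section, transmissions have $O(\log n)$ bits and include the label of the sender. The graph need not be connected. When a set of nodes is {\em given}, every node knows whether it belongs to the set. The families $\sF$ and $\sP$ are taken with $k=\Delta$.

\subsection{Approximate sums and flows}

A {\em $(1+\eta)$-estimate} of a number $a\ge0$ is a number between $a/(1+\eta)$ and $(1+\eta)a$. We always have $1/\polylog n\le\eta\le1$.

\begin{lem}\label{lem:sum}
Let $X\subseteq V$ be given, and let each $u\in X$ hold a value between $2^{-\polylog n}$ and $2^{\polylog n}$. In $\tO(\Delta)$ time-slots, every $v\notin X$ can compute a $(1+\eta)$-estimate of the sum of the values held in $N(v)\cap X$.
\end{lem}

\proof
Put $\delta=\eta/6$. For each of the $\polylog n$ relevant integers $i$, the nodes with a value in $[2^i,2^{i+1})$ run an $(n,\Delta,\delta)$-selector. They send their values, rounded down with relative error at most $\delta$. Node $v$ adds the values of the distinct neighbors it hears. In each class it misses at most a fraction $\delta$ of the nodes, and hence at most a fraction $2\delta$ of their sum. Its result is between $1-3\delta\ge1/(1+\eta)$ and $1$ times the true sum.
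\eproof

Let $T\subseteq W\subseteq V$. Let {\em level} $i$ consist of the nodes at distance $i$ from $T$ in the induced graph $G[W]$. Suppose that the nodes of levels $0,\ldots,\rho$ hold integer weights between $0$ and $n^3$. The {\em flow to $T$} is the following process: for $i=\rho,\ldots,1$, every node of level $i$ divides all that it holds equally among its neighbors in level $i-1$. The flow preserves the total weight, and the weight of a node ends up at nodes of $T$ that are nearest to it.

\begin{lem}\label{lem:flow}
Let $T\subseteq W\subseteq V$ be given and let $\rho\le\polylog n$. Each of the following takes $\tO(\Delta)$ time-slots.
\begin{description}
\item[i).] Every node of level at most $\rho$ learns its level, and receives a message from one of its nearest nodes in $T$.
\item[ii).] Every node of $T$ learns a $(1+\eta)$-estimate of the amount it holds at the end of the flow to $T$.
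\end{description}
\end{lem}

\proof
{\bf i).} For $i=0,\ldots,\rho-1$, level $i$ runs an $(n,\Delta,1/2)$-selector, each node forwarding one message. The nodes of $W$ that have no level yet and hear something form level $i+1$.

\noindent{\bf ii).} We apply Lemma~\ref{lem:sum} with $\eta'=\eta/(4\rho)$, twice for each $i=\rho,\ldots,1$. First, every node of level $i$ estimates its number of neighbors in level $i-1$. It divides its estimated holding by this estimate, and so obtains an estimated share. Then every node of level $i-1$ estimates the sum of the nonzero shares of its neighbors in level $i$, and adds its own weight. Each level contributes a factor of at most $(1+\eta')^2$ to the error, and $(1+\eta')^{2\rho}\le1+\eta$. All nonzero values lie between $n^{-\rho}/2$ and $2n^4$, so Lemma~\ref{lem:sum} does apply.
\eproof

\subsection{Covering the neighborhoods by clusters}

\begin{defi}
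A {\em cover of radius $\rho$} consists of sets $W_1,\ldots,W_{b+1}\subseteq V$ and a {\em color} $c(v)\in[b+1]$ for every node $v$, with $N[v]\subseteq W_{c(v)}$. The components of $G[W_c]$ are the {\em clusters} of color $c$. Each cluster has one {\em center}, whose distance inside the cluster from every member is at most $\rho$. The cluster of color $c(v)$ that contains $v$, and hence $N[v]$, is the {\em home} of $v$.
\end{defi}

\noindent
Put
\[
\varepsilon=\frac1{12b},\qquad J=\left\lceil\frac{\log(3n^2)}{\log(1+\varepsilon)}\right\rceil=O(\log^2n),\qquad \rho=b(6J+6)=O(\log^3n).
\]

\noindent{\bf Description of Protocol {\sc cover}.}
The colors $c=1,\ldots,b+1$ are treated in turn. Let $U$ be the set of nodes that have no color when the turn of $c$ begins. We start with $W=V$ and with every node a center, and perform $b$ {\em phases}.

In phase $i$, distances $d(\cdot,\cdot)$ refer to $G[W]$ as it is at the start of the phase. Every $x\in W$ first learns its distance $d_0(x)$ from the set of centers. A center is {\em red} if the $i$-th bit of its label is $1$. Every red center is initially {\em open} and has {\em credit} $1/n$. Steps $j=0,\ldots,J$ follow. Let $T_j$ be the set of open centers at the start of step $j$.

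\begin{enumerate}
\item Every $x\in W$ learns $d(T_j,x)$, if this is at most $\rho$.
\item A node $x\in U\cap W$ takes weight $1$ if $j$ is the first step of the phase in which
\begin{equation}\label{eq:reach}
d(T_j,x)\le d_0(x)+6(j+1).
\end{equation}
All other nodes take weight $0$.
\item Every $t\in T_j$ learns a $2$-estimate of the amount it gets in the flow to $T_j$. If the estimate exceeds $\varepsilon$ times its credit, then $t$ adds the estimate to its credit. Otherwise $t$ {\em closes}, and we put $j_t=j$.
\end{enumerate}

\noindent
We shall see that every red center closes. For $x\in W$, define
\begin{equation}\label{eq:g}
g(x)=\min_{t\ \rm red}\bigl(d(t,x)-6j_t\bigr)-d_0(x)=\min_{0\le j\le J}\bigl(d(T_j,x)-6j\bigr)-d_0(x).
\end{equation}
The two expressions agree because $T_j=\{t: j_t\ge j\}$. In a component with no red center, $g=\infty$. The {\em rim} of the phase is the set of nodes with $1\le g(x)\le6$. The phase ends as follows: the nodes with $g(x)\in\{3,4\}$ leave $W$, and the only centers that remain centers are the red ones and those with $g\ge5$.

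After phase $b$ we put $W_c=W$. The nodes of $U$ that were in none of the $b$ rims take color $c$.

\begin{thm}\label{thm:cover}
Protocol {\sc cover} computes a cover of radius $\rho$ in $\tO(\Delta)$ time-slots. Every node knows its color, the sets $W_c$ that contain it, and the colors in which it is a center.
\end{thm}

\proof
In one phase, each node takes weight $1$ at most once. So no credit exceeds $1/n+2|U|\le3n$. A center that stays open multiplies its credit by more than $1+\varepsilon$. By the choice of $J$, every red center therefore closes in some step $j_t\le J$.

\medskip
\noindent{\bf Claim 1.} {\em After phase $i$, every node of $W$ is within distance $i(6J+6)$ of a center in $G[W]$, and the centers of any one component of $G[W]$ agree on the first $i$ bits of their labels.}

\smallskip
\noindent{\bf Proof.}
The claim holds for $i=0$. Assume it for $i-1$. Then $d_0(x)+6(J+1)\le\rho$ for all $x\in W$, so distances up to $\rho$ suffice for phase $i$. In particular, by the second expression in (\ref{eq:g}), every node of $W$ either knows $g(x)$ or knows that $g(x)>6$.

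Let $g(x)\le2$, and let $t$ attain the minimum in (\ref{eq:g}). For $y$ on a shortest path from $x$ to $t$, we have $d(t,y)=d(t,x)-d(x,y)$ and $d_0(y)\ge d_0(x)-d(x,y)$. Hence $g(y)\le g(x)$, and the whole path stays in $W$. Its length is $g(x)+d_0(x)+6j_t\le d_0(x)+6J+2$.

Let $g(x)\ge5$, and let $y$ lie on a shortest path from $x$ to a nearest center. In passing from $x$ to $y$, the term $d_0$ drops by exactly $d(x,y)$, and the minimum in (\ref{eq:g}) drops by at most $d(x,y)$. Hence $g(y)\ge g(x)$. The whole path stays in $W$, and its endpoint remains a center. This proves the first assertion.

The values of $g$ at adjacent nodes differ by at most $2$. So each new component lies within an old one, and has either $g\le2$ throughout or $g\ge5$ throughout. In the first case all its centers are red. In the second case none is, because red centers have $g\le0$. This proves the second assertion.

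\medskip
\noindent{\bf Claim 2.} {\em The rim of a phase contains at most $|U|/(2b)$ nodes of $U$.}

\smallskip
\noindent{\bf Proof.}
We may assume that $U\neq\emptyset$. Let $x\in U$ be in the rim. Since $g(x)\le6$, Ineq.~(\ref{eq:reach}) holds in some step. Let $j$ be the first one. The weight of $x$ flows to centers $t\in T_j$ with $d(t,x)\le d_0(x)+6(j+1)$. If one of them had $j_t\ge j+1$, we would have $g(x)\le0$. So all of them close in step $j$.

It follows that the number of nodes of $U$ in the rim is at most the total amount that the centers get in their closing steps. In its closing step, a center gets at most $2\varepsilon$ times its credit. The credits add up to at most $1+2|U|\le3|U|$. The total is thus at most $6\varepsilon|U|=|U|/(2b)$.

\medskip
Labels are distinct, so by Claim~1 every component of $G[W_c]$ has exactly one center, within distance $\rho$ of all its nodes. Suppose that $N[v]\subseteq W$ at the start of a phase, and that a node of $N[v]$ leaves $W$ in that phase. Then $1\le g(v)\le6$, so $v$ is in the rim. Hence $N[v]\subseteq W_c$ for every $v$ that takes color $c$. By Claim~2, at least half of $U$ takes color $c$, so $b+1$ colors suffice. The protocol consists of $\polylog n$ applications of Lemma~\ref{lem:flow}.
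\eproof

\subsection{Choosing the seeds}

\begin{lem}\label{lem:seeds}
Suppose that Protocol {\sc cover} has been run and that every node holds at most $n$ tests. In $\tO(\Delta)$ time-slots, every cluster can choose a list of $32b$ seeds, known to all its members, so that every test of every node $v$ is met by the list of the home of $v$.
\end{lem}

\proof
The colors are treated in turn. For color $c$ we use Lemma~\ref{lem:flow} with $W=W_c$, with $T$ the set of centers, and with $\eta=1/(8b)$. In all clusters of this color at once, the center can then estimate the total weight of its cluster and send a message to its members.

Fix a cluster. Call a test {\em pending} if it is held by a node whose home is this cluster and it is not met by the seeds chosen so far. Let $P$ be the number of pending tests, counted with multiplicity. The next seed is fixed one bit at a time. For a bit string $\pi$, let $\Phi(\pi)$ be the number of pairs formed by a pending test and a seed in that test with prefix $\pi$. For the empty prefix, $\Phi\ge Pn^2/8$.

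Every node can compute its own contribution to $\Phi(\pi)$, an integer at most $n^3$. Given the current prefix $\pi$, the center estimates $\Phi(\pi0)$ and $\Phi(\pi1)$, and announces the extension with the larger estimate. The value of $\Phi$ on this extension is at least $\Phi(\pi)/(2(1+\eta)^2)$. After $2b$ bits we have a seed $s$ with
\[
\Phi(s)\ \ge\ \frac{P}{8(1+\eta)^{4b}}\ \ge\ \frac P{16}.
\]
Thus $s$ meets a sixteenth of the pending tests. Initially $P\le n^2$, and $n^2(15/16)^{32b}<1$.
\eproof

A {\em schedule} is a sequence of sets of transmitters, one for each time-slot, in which every node knows its own time-slots. A schedule can be replayed with new messages, and the same transmissions then succeed.

Once the lists are chosen, a set $X$ of nodes {\em plays} a family $\sG$ by following this schedule. There is one time-slot for each color $c$, each $i\in[32b]$ and each $F\in\sG$. In it, a node $u\in X\cap W_c$ transmits if and only if $h_s(u)\in F$, where $s$ is the $i$-th seed of the cluster of color $c$ that contains $u$. The schedule has length $O(|\sG|\log^2n)$. Its key property is that, in the time-slots of color $c(v)$, all nodes of $X\cap N[v]$ use the seeds of the home of $v$.

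\subsection{The local broadcast protocol}

\noindent{\bf Description of Protocol {\sc local}.}
The nodes first run {\sc cover}. Let $\sF$ be the selector of Theorem~\ref{thm:sel} with $\delta=1/(64b)$. Each node $v$ keeps a set $A_v\subseteq N[v]$, initially $\{v\}$. There are $b$ {\em epochs}, each with three steps.

\begin{enumerate}
\item If $|A_v|\le\Delta$, then for every label $u\in[n]\setminus A_v$ node $v$ forms the test of Lemma~\ref{lem:tests}(i) for $A_v$ and $u$.
\item The clusters choose their lists by Lemma~\ref{lem:seeds}.
\item All nodes play $\sF$, sending their labels. Node $v$ adds to $A_v$ every label it hears.
\end{enumerate}

\noindent
After the last epoch, for every $u\in A_v\setminus\{v\}$, node $v$ forms the test of Lemma~\ref{lem:tests}(ii) for $A_v\setminus\{u\}$ and $u$. The clusters choose their lists once more. All nodes then play $\sP$, sending their messages.

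\begin{thm}\label{thm:main}
On every symmetric network of maximum degree $\Delta$, Protocol {\sc local} completes local broadcast and terminates in $\tO(\Delta)$ time-slots in the BB model. Every node then knows its neighbors, and each further local broadcast takes $O(\Delta\log^2n)$ time-slots.
\end{thm}

\proof
Consider a node $v$ at the start of an epoch, and let $S=N[v]\setminus A_v$. Suppose that $S\neq\emptyset$, so that $|A_v|\le\Delta$. We show that $v$ hears at least half of $S$.

Consider the seeds $s$ of the home of $v$ for which $h_s$ is a permutation. For each of them, $\sF$ isolates $h_s(u)$ in $h_s(S)$ for all but $\delta|S|$ nodes $u\in S$. There are at most $32b$ such seeds, so at least half of the nodes $u\in S$ are isolated under all of them. Fix such a node $u$. One of these seeds, say $s$, belongs to the test that $v$ formed for $u$. Let $F\in\sF$ satisfy $F\cap h_s(S)=\{h_s(u)\}$. By the test, $F$ is disjoint from $h_s(A_v)$. In the corresponding time-slot, $u$ is therefore the only transmitter in $N[v]$, and $v$ hears it.

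After $b$ epochs, then, $A_v=N[v]$ for every $v$. By the last tests, for every $u\in N(v)$ the play of $\sP$ has a time-slot in which $u$ is the only transmitter in $N[v]$. This schedule has length $O(\Delta\log^2n)$ and can be replayed. The total time follows from Theorems~\ref{thm:sel} and~\ref{thm:cover} and Lemma~\ref{lem:seeds}.
\eproof

A much shorter schedule suffices if a node has to hear only one neighbor.

\begin{thm}\label{thm:short}
Let $X\subseteq V$ be given. In $\tO(\Delta)$ time-slots the nodes can compute a schedule of length $O(\log^3n)$ in which only nodes of $X$ transmit, and every node with a neighbor in $X$ receives a message.
\end{thm}

\proof
Run {\sc cover}. Every $v$ with a neighbor in $X$ forms the test of Lemma~\ref{lem:tests}(iii) for $N(v)\cap X$ and $v$. The clusters choose their lists, and $X$ plays $\sQ$.
\eproof

\section{Broadcast and multi-broadcast operations}\label{sec:multi}

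\subsection{The BB model}

In a {\em signalling round}, an arbitrary set of nodes {\em signal}, and every other node learns whether at least one of its neighbors signals. The next lemma lets all nodes use at once the trick of Kowalski and Pelc \cite{KP04}, in which a known transmitter serves to detect collisions.

\begin{lem}\label{lem:signal}
After a set-up of $\tO(\Delta)$ time-slots, each signalling round takes $O(\log^3n)$ time-slots.
\end{lem}

\proof
Apply Theorem~\ref{thm:short} with $X=V$ and run the schedule once. Every node $v$ records a time-slot in which it hears a neighbor $u$. In a signalling round, the nodes that signal transmit $1$ in all time-slots, and the others transmit $0$ according to the schedule. Suppose that $v$ does not signal. If no neighbor of $v$ signals, $v$ receives $0$ in its recorded time-slot. If only $u$ signals, it receives $1$. In every other case there is a collision and it receives nothing.
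\eproof

The rest of the protocol combines known devices: waves of signals \cite{GH13a}, a search on the prefixes of the identifiers \cite{CD19}, and pipelining on layers taken modulo three \cite{BII93}.

\medskip
\noindent{\bf Description of Protocol {\sc multi}.}
The nodes run {\sc local} and the set-up of Lemma~\ref{lem:signal}. Four stages follow.

\begin{enumerate}
\item {\em Leader and layers.} A {\em wave} consists of $D$ signalling rounds. Its initiators signal throughout, and every other node signals from the round after it first detects a signal. With $b$ waves, the nodes find the largest label by binary search. Its owner is the leader. One more wave, initiated by the leader, tells every node its distance from the leader. Let $L_\ell$ be the set of nodes at distance $\ell$. After a local broadcast of these distances, every node of $L_\ell$, $\ell\ge1$, picks a parent in $L_{\ell-1}$.

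\item {\em Downward pipeline.} For $a=0,1,2$, the nodes apply Theorem~\ref{thm:short} to the union $X_a$ of the layers $L_\ell$ with $\ell\equiv a\pmod 3$. The three schedules together form a {\em frame}. To send a sequence of packets from the leader, layer $L_\ell$ transmits the $j$-th packet in frame $j+\ell$.

\item {\em Ranking.} For $i=1,\ldots,b$, the nodes learn which $i$-bit prefixes occur among the identifiers of the messages. There are at most $2r$ candidates, the one-bit extensions of the previous prefixes, and they are numbered lexicographically. A node initially {\em marks} the candidates that occur in its own messages. In signalling round $3j+D-\ell$, the nodes of $L_\ell$ that have marked candidate $j$ signal, and the nodes of $L_{\ell-1}$ that detect a signal mark it too. The leader then sends its marks down the pipeline. At the end all nodes know all identifiers, so the messages have ranks $1,\ldots,r$.

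\item {\em Delivery.} The message of rank $j$ climbs to the leader along parents. Its holder in $L_\ell$ transmits it, with the label of the parent, in time-slot $3j+D-\ell$ of this stage. Finally, the leader sends the $r$ messages down the pipeline.
\end{enumerate}

\begin{thm}\label{thm:bb}
On every connected symmetric network, Protocol {\sc multi} completes the multi-broadcast of $r$ messages and terminates in $\tO(D+\Delta+r)$ time-slots in the BB model. In particular, broadcast takes $\tO(D+\Delta)$ time-slots.
\end{thm}

\proof
The neighbors of a node lie in three consecutive layers, and these have distinct residues modulo three. This has three consequences.

In Stage~2, the neighbors in $X_{\ell\bmod3}$ of a node of $L_{\ell+1}$ are exactly its neighbors in $L_\ell$. So it hears one of them in frame $j+\ell$, and $p$ packets reach all nodes in $D+p$ frames.

In Stage~3, the layers that signal in a given round are congruent modulo three. So in round $3j+D-\ell$ the nodes of $L_{\ell-1}$ do not signal, and they detect signals from $L_\ell$ only. Hence the leader marks a candidate if and only if some node marked it initially.

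In Stage~4, distinct messages that climb in the same time-slot are in layers at least three apart. So every parent listens and receives without collision.

The set-ups take $\tO(\Delta)$ time-slots. The rest consists of $O((D+r)\log n)$ signalling rounds, frames and single time-slots.
\eproof

\subsection{The UB model}

Here we use two more published results.

\begin{thm}\label{thm:rg}{\em\cite{RG20}}
There is a deterministic message-passing algorithm that, in $\polylog n$ rounds, partitions the nodes of any graph into $O(\log n)$ classes such that every component of the graph induced by a class has diameter $O(\log n)$.
\end{thm}

\begin{thm}\label{thm:gpx}{\em\cite{GPX07}}
Given the topology of a connected symmetric network, one can efficiently compute a schedule of length $O(D+\Delta\log n+\log^3n)$ that performs gossiping in the UB model.
\end{thm}

\noindent
The {\em record} of a node consists of its label, its list of neighbors and its messages.

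\begin{thm}\label{thm:ub}
In the UB model, for every $R\le n$, all nodes of a symmetric network can learn the records of all nodes within distance $R$ in $\tO(R+\Delta)$ time-slots. In particular, gossiping and multi-broadcast take $\tO(D+\Delta)$ time-slots.
\end{thm}

\proof
Call a schedule an {\em $R$-schedule} if, when every transmitter sends all the data it holds, the data of each node reach all nodes within distance $R$. Repeating it $p$ times gives a $pR$-schedule. Theorem~\ref{thm:main} provides the records and a $1$-schedule. We show that, after $\polylog n$ repetitions of an $R$-schedule, the nodes can compute a $2R$-schedule of length
\begin{equation}\label{eq:len}
O\bigl((R+\Delta+\log^2n)\log^2n\bigr).
\end{equation}
This length does not depend on that of the previous schedule, so the theorem follows by doubling.

Let $G'$ join two nodes when their distance in $G$ is at most $4R+1$. Consider the partition of $G'$ given by Theorem~\ref{thm:rg}. For a component $C$ of a class, let $C^+$ be the set of nodes within distance $2R$ of $C$ in $G$. A path of length at most $4R+1$ between two nodes of $C$ lies inside $C^+$. Hence $G[C^+]$ is connected and has diameter $O(R\log n)$. Two components of the same class are at distance at least $4R+2$, so their sets $C^+$ are disjoint and not adjacent.

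The new schedule treats the classes in turn. For each class, all sets $C^+$ follow the schedules of Theorem~\ref{thm:gpx} for the graphs $G[C^+]$, padded to a common length. They do not interfere with one another. Every ball of radius $2R$ lies in some $C^+$, so this is a $2R$-schedule, and its length is given by (\ref{eq:len}).

The class of a node is determined by the records within distance $R\polylog n$ of it. So the records within distance $R\polylog n$ of a node $v$ also determine every graph $G[C^+]$ that contains $v$, and hence the time-slots of $v$. Node $v$ collects these records in $\polylog n$ repetitions of the $R$-schedule.
\eproof

\noindent
Theorem~\ref{thm:ub} also shows that any deterministic $R$-round message-passing algorithm can be simulated in $\tO(R+\Delta)$ time-slots.

\subsection{Strongly connected directed networks}\label{sec:directed}

In this subsection the network is directed and $\Delta$ is its maximum in-degree. With no assumption on connectivity, the quadratic cost is unavoidable. Indeed, if a sink has $\Delta$ sources as in-neighbors and these have no incoming edges, then the transmissions of the possible sources must form a strongly-selective family. Strong connectivity provides the feedback that our method needs.

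\begin{thm}\label{thm:dir}
On strongly connected networks, gossiping takes $\tO(D^2\Delta)$ time-slots in the UB model.
\end{thm}

\proof
The procedure of Lemma~\ref{lem:flow}(i), run for $D$ levels, works on directed networks. It takes a message from any set of nodes to all nodes in $\tO(D\Delta)$ time-slots. With $b$ such broadcasts the nodes elect a leader. We treat the whole network as a single cluster, whose list of seeds the leader chooses greedily and then broadcasts.

Let $B_i$ be the set of nodes that have a path of length at most $i$ to the leader, and let $B_{-1}=\emptyset$. Suppose that the leader knows the in-neighbors of all nodes of $B_{i-1}$. It forms the tests of Lemma~\ref{lem:tests}(ii) for these nodes, as in Protocol {\sc local}, and broadcasts a list that meets them. When $\sP$ is played with this list, every node of $B_{i-1}$ hears all its in-neighbors. So $D$ plays bring all the data of $B_i$ to the leader.

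Now perform the $b$ epochs of {\sc local} for the nodes of $B_i$, with in-neighbors in place of neighbors. In each epoch the leader collects the sets $A_v$ for $v\in B_i$, it broadcasts a list that meets their tests, and all nodes play $\sF$. By the proof of Theorem~\ref{thm:main}, the nodes of $B_i$ learn their in-neighbors. The leader collects these too.

Passing from $B_{i-1}$ to $B_i$ has taken $\tO(D\Delta)$ time-slots. For $i=D$ the leader has all the messages, and it broadcasts them.
\eproof

\section{Broadcast with known neighbors}\label{sec:bgi}

We turn to the model of \cite{BGI92,KP04,BV11}. The network is symmetric and connected, every node knows the labels of its neighbors, and the bandwidth is unbounded. A node other than the source may transmit only after it has received a message. No bound on $D$ or $\Delta$ is known. Every transmission will carry the source message and the current time.

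\begin{thm}\label{thm:bgi}
In this model there is a deterministic protocol that completes broadcast in $\tO(D\sqrt n)$ time-slots.
\end{thm}

\proof
Let $L_i$ be the set of nodes at distance $i$ from the source, and let $d$ be a power of two with $\sqrt n\le d<2\sqrt n$. We construct schedules $\sD_0,\sD_1,\ldots$, all of one fixed polylogarithmic length. In $\sD_i$ only nodes of $L_i$ transmit, and every node of $L_{i+1}$ receives a message. The first time $\sD_i$ is run, every node of $L_{i+1}$ learns its layer, and records a time-slot in which it receives. The sender in that time-slot is its parent. In $\sD_0$ the source transmits alone, and names one of its neighbors $z$.

Suppose that $\sD_0,\ldots,\sD_{j-1}$ have been constructed and run, where $j\ge1$. By replaying them, the source can {\em publish} any data to $L_1,\ldots,L_j$ in $\tO(j)$ time-slots.

\medskip
\noindent{\bf Claim.} {\em Let some nodes of $L_j$ hold keys of $O(\log n)$ bits. In $\tO(j)$ time-slots the source can {\em select} a node with the largest key and publish its label and its list of neighbors, or else publish that there is no key.}

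\smallskip
\noindent{\bf Proof.}
We first show how the source learns the {\sc or} of bits held in $L_j$. For $i=j-1,\ldots,1$, replay $\sD_{i-1}$ while the nodes of $L_{i+1}$ with bit $1$ transmit in all its time-slots. A node of $L_i$ misses its parent in its recorded time-slot exactly when it has such a neighbor. It takes bit $1$ in that case and bit $0$ otherwise. Finally, $z$ transmits its bit, and in the same time-slot the other nodes of $L_1$ with bit $1$ transmit. The source receives $0$ from $z$ if and only if the {\sc or} is $0$.

With $O(\log n)$ such queries, each followed by a publication, the source finds the largest pair (key, label) by binary search. Its owner sends its list to the source along parents, while all other nodes are silent. This proves the claim.

\medskip
To construct $\sD_j$ we solve $2b$ instances in turn, one for each bit position and each bit value. The {\em senders} $X$ of an instance are the nodes of $L_j$ whose label has that value in that position. Its {\em receivers} $Y$ are the neighbors of senders whose label has the opposite value. The sets $X$ and $Y$ are disjoint, every sender knows its neighbors in $Y$, and every node of $L_{j+1}$ is a receiver in some instance. A receiver is {\em covered} once it is adjacent to a sender selected in the current instance. All senders know the covered receivers from the published lists. An instance is solved in five steps.

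\begin{enumerate}
\item While some sender has more than $d$ uncovered neighbors in $Y$, select such a sender. This happens at most $|Y|/d$ times.

\item For $\ell=1,2,4,\ldots,d$, the senders run the family of Lemma~\ref{lem:measure}, transmitting the published lists. An uncovered receiver declares itself {\em light} if, for some $\ell$, it receives in at least a sixteenth of the time-slots. A light receiver has fewer than $16d$ neighbors in $X$, and it is now allowed to transmit. An uncovered receiver that is not light has more than $d$ neighbors in $X$.

\item Let $H$ be the bipartite graph formed by the edges between senders and light receivers. By Steps~1 and~2, its maximum degree is at most $16d$. One time-slot of $H$ is simulated by two of $G$: only senders may transmit in the first, and only light receivers in the second. A node ignores the time-slot of its own side, and it ignores both if it transmits. Apply Theorems~\ref{thm:main} and~\ref{thm:short} to $H$. In $\tO(d)$ time-slots, every sender learns which of its neighbors are light, and the senders obtain a schedule of length $O(\log^3n)$ that reaches all light receivers.

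\item Call a receiver {\em remaining} if it is neither covered nor light. Every sender now knows its remaining neighbors. While there are remaining receivers, select a sender adjacent to the largest number of them. Each of them has more than $d$ neighbors in $X$, so a selection covers at least a fraction $d/|X|$ of them. There are thus $O(1+(|X|/d)\log n)$ selections.

\item From the published lists, every selected sender forms the same tests: for each covered receiver $v$, the test of Lemma~\ref{lem:tests}(iii) for the set of selected neighbors of $v$ and for $v$. They all compute the same $O(\log n)$ seeds that meet these tests. Together with $\sQ$, these seeds give the selected senders a schedule of length $O(\log^2n)$ that reaches all covered receivers.
\end{enumerate}

\noindent
The source publishes the end of Steps~1 and~4, and the other steps have fixed durations. The schedule $\sD_j$ is the concatenation of the schedules of Steps~3 and~5 over all instances.

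Since $Y\subseteq L_{j-1}\cup L_j\cup L_{j+1}$, the construction of $\sD_j$ takes
\[
\tO\Bigl(d+D+\frac Dd\bigl(|L_{j-1}|+|L_j|+|L_{j+1}|\bigr)\Bigr)
\]
time-slots. The sum over $j<D$ is $\tO(Dd+D^2+Dn/d)$, which is $\tO(D\sqrt n)$ when $D\le\sqrt n$. To handle larger $D$, we use alternate time-slots for a depth-first traversal by a token that carries the list of visited nodes. The traversal ends within $O(n)$ time-slots.
\eproof

\section{Conclusions and open problems}\label{sec:concl}

On symmetric networks, deterministic protocols need not pay for the size of strongly-selective families. Approximate sums over neighborhoods are enough to cluster the network, and the clusters can then adapt a small selector to the graph at hand. As a result, the spontaneous complexity of local broadcast, broadcast and multi-broadcast is now known, up to polylogarithmic factors, as a function of $D$, $\Delta$ and $r$.

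Several questions remain. The first is to reduce the powers of $\log n$, ideally to the $O(\Delta\log n)$ of randomized local broadcast.

With known neighbors, a factor of about $\sqrt D$ separates Theorem~\ref{thm:bgi} from the lower bound of \cite{BV11}. It arises because every selection passes through the source.

Directed networks are less well understood. We do not know whether gossiping on strongly connected networks can be done in $\tO(D\Delta)$ time-slots. Our results also leave untouched the doubly logarithmic gap between the $\Omega(n\log D)$ lower bound for directed broadcast \cite{CMS01} and the upper bound of \cite{CD18}.

\end{document}
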